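\documentclass[11pt,oneside]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fI}{\mathfrak{I}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\sY}{\mathsf{Y}}
\newcommand{\sQ}{\mathsf{Q}}
\newcommand{\sT}{\mathsf{T}}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Hom}{Hom}
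\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\trd}{trd}
\DeclareMathOperator{\brk}{brk}
\DeclareMathOperator{\grk}{grk}
\DeclareMathOperator{\codim}{codim}

\begin{document}
\title[Hardy--Littlewood asymptotics for noncommutative forms]{Dimension independent Hardy--Littlewood asymptotics for noncommutative forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A noncommutative polynomial $f(x_1,\ldots,x_s)$ over a number field $F$ can be evaluated on any semisimple $F$-algebra $A$, and one may count the solutions of $f(x)=b$ of bounded height in an order of $A$. For division algebras this problem was posed by Arala, Getz, Hou, Hsu, Li and Wang, who treated signed sums of squares of quaternions. We solve it for polynomials of every degree and of sufficiently large rank, with a rank threshold that does not depend on $A$.

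The first theorem gives the Hardy--Littlewood formula for $R$ polynomials of degree $d$, on every finite-dimensional semisimple algebra, as soon as the commutative images of their leading forms have Birch rank at least $C(d)R^d$. This extends theorems of Birch and Skinner from $\Q$ and number fields to matrix algebras and division algebras. The second theorem allows the commutative image to vanish, and applies to every form of large geometric rank on every central simple algebra of large degree. The proofs combine a small ball estimate for multilinear polynomials in random matrices with a mean value theorem that transfers such estimates from the reals to the integers.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a number field, let $A\neq0$ be a finite-dimensional semisimple $F$-algebra, and let $\Lambda\subseteq A$ be an order. Examples are $\Mat_n(\Z)$, a maximal order in a division algebra, and the integral group ring of a finite group. Let $f=(f_1,\ldots,f_R)$ be a tuple of polynomials of degree $d\geq2$ in noncommuting variables $x_1,\ldots,x_s$, with coefficients in $F\cap\Lambda$. Write $A_\R:=A\otimes_\Q\R$. Given $w\in C_c^\infty(A_\R^s)$ and a congruence class $\Omega=x_0+M\Lambda^s\subseteq\Lambda^s$, where $M$ is a positive integer, we study the counting function
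\[
\cN(P,b):=\sum_{x\in\Omega,\ f(x)=b}w(x/P),\qquad b\in\Lambda^R,
\]
as $P\to\infty$. The expected answer is a product of local densities.

\begin{defn}\label{def:HL}
Let $W\subseteq A^R$ be a $\Q$-subspace containing the values of $f$. Set $\Lambda_W:=W\cap\Lambda^R$, $N:=s\dim_\Q A$ and $r:=\dim_\Q W$. Normalize Lebesgue measures so that $\Lambda^s$ and $\Lambda_W$ have covolume $1$. For a prime $p$, let $\mu_p$ be the Haar probability measure on $\Lambda^s\otimes\Z_p$, and let $\Omega_p$ be the closure of $\Omega$ there. We say that $f$ satisfies the \emph{Hardy--Littlewood formula on $\Lambda$ with target $W$} if the following hold for all $w$ and $\Omega$:
\begin{enumerate}
\item The pushforward of $w(x)dx$ by the degree $d$ part $f^{[d]}$ of $f$ has a continuous density $\fI$ on $W_\R$.
\item For $b\in\Lambda_W$, the limits
\[
\fS_p(b):=\lim_{j\to\infty}p^{jr}\mu_p\{x\in\Omega_p:f(x)\equiv b\bmod p^j\}
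\]
exist, and their product converges absolutely.
\item There is $\delta>0$ such that, uniformly in $P\geq1$ and $b\in\Lambda_W$,
\[
\cN(P,b)=\fI(b/P^d)\prod_p\fS_p(b)\cdot P^{N-dr}+O(P^{N-dr-\delta}).
\]
\end{enumerate}
\end{defn}

The \emph{Birch rank} $\brk(G)$ of a commutative form $G$ in $s$ variables is the codimension of $\{\nabla G=0\}$ in $\overline F^s$. For a tuple of forms, it is the least Birch rank of a non-trivial $\overline F$-linear combination. Birch \cite{Bir62} proved the Hardy--Littlewood formula over $\Q$ for forms whose singular locus has large codimension, and Skinner \cite{Ski97} showed that over a number field $F$ the required codimension is independent of $[F:\Q]$.

Arala, Getz, Hou, Hsu, Li and Wang \cite[\S1]{AGH24} posed the problem of finding the asymptotics of $\cN(P,0)$ for a general noncommutative polynomial on a central division algebra. They solved it for $\pm x_1^2\pm\cdots\pm x_s^2$ with $s\geq9$, on quaternion algebras over $\Q$ ramified at $2$ and $\infty$. They left open non-diagonalizable quadratic forms, as well as algebras of degree $n\geq3$, for which they tentatively suggested that their method might handle $s>4n$ squares.

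We show that the noncommutative analog of Skinner's theorem holds in every degree: the number of variables need not grow with the algebra. Set
\[
C(d):=(d!)^2\,(140\,d^3\,2^d)^{d-1},
\]
and let $\overline{f_i}\in F[x_1,\ldots,x_s]$ be the image of $f_i^{[d]}$ in the commutative polynomial ring.

\begin{thm}[All semisimple algebras]\label{thm:A}
Suppose that $\brk(\overline{f_1},\ldots,\overline{f_R})\geq C(d)R^d$. Then, for all $A$ and $\Lambda$ as above, $f$ satisfies the Hardy--Littlewood formula on $\Lambda$ with target $A^R$.
\end{thm}

For instance, Theorem \ref{thm:A} applies to every noncommutative lift of a non-singular form in at least $C(d)$ variables.

\begin{cor}\label{cor:Hasse}
In the setting of Theorem \ref{thm:A}, assume that the $f_i$ are homogeneous. Let $\mathcal X$ be the $\Q$-variety of zeros $x\in A^s$ of $f$ at which the differential of $f:A^s\to A^R$ is surjective.
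\begin{enumerate}
\item $\mathcal X$ satisfies the Hasse principle and weak approximation.
\item If $\overline{f_1},\ldots,\overline{f_R}$ have a non-singular common zero over every completion of $F$, then $\mathcal X(\Q)\neq\emptyset$, and $f$ has $\asymp P^{(s-dR)\dim_\Q A}$ zeros of norm at most $P$ in $\Lambda^s$.
\end{enumerate}
\end{cor}

Theorem \ref{thm:A} says nothing about forms such as $\sum_i[x_{2i-1},x_{2i}]^2$, whose commutative image is zero. These are covered by our next result. The \emph{coefficient tensor} of a form $\sum c_{l_1\ldots l_d}x_{l_1}\cdots x_{l_d}$ is the $d$-linear form $c(v_1,\ldots,v_d)=\sum c_{l_1\ldots l_d}v_{1,l_1}\cdots v_{d,l_d}$ on $F^s$. Following \cite{KMZ20}, its \emph{geometric rank} is
\[
\grk(c):=\codim\bigl\{(v_1,\ldots,v_{d-1})\in(\overline F^s)^{d-1}:c(v_1,\ldots,v_{d-1},\cdot)=0\bigr\}.
\]
For a central simple algebra $A$, we denote the kernel of the reduced trace $\trd$ by $A^0$.

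\begin{thm}[Central simple algebras of large degree]\label{thm:B}
Let $f$ be a single noncommutative form of degree $d$ whose coefficient tensor has geometric rank at least $C(d)$. Let $A$ be a central simple $F$-algebra of degree $n\geq d\,C(d)$. Then $f$ satisfies the Hardy--Littlewood formula on $\Lambda$. The target is $A^0$ if $f$ is a sum of commutators in the free algebra, and is $A$ otherwise.
\end{thm}

For $d=2$ the hypothesis on $f=\sum c_{ij}x_ix_j$ is simply that the matrix $(c_{ij})$ has rank at least $C(2)=17920$. No symmetry is assumed.

\begin{rem}~
\begin{enumerate}
\item Only the hypotheses are independent of the dimension. The exponent $\delta$ and the implied constant in Definition \ref{def:HL} depend on $A$.
\item Semisimplicity cannot be dropped. If $A=\Q\oplus J$ with $J^2=0$, then every form of degree $d$ vanishes on $J^s$. This gives $\gg P^{s\dim J}$ zeros, which exceeds $P^{(s-d)\dim A}$ once $d\dim J>s-d$.
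\item We have not optimized $C(d)$. For sums of squares of quaternions, \cite{AGH24} needs far fewer variables and has a much better error term. We also use in an essential way that the coefficients of $f^{[d]}$ are central.
\end{enumerate}
\end{rem}

\subsection{Methods and outline of proof}

In coordinates, $f$ is a system of $r$ polynomials on $\Z^N$. Let $\Gamma$ be its polarization. Weyl differencing bounds the normalized exponential sum at $\alpha\in\R^r/\Z^r$, up to logarithms, by $U(\alpha\cdot\Gamma;P)^{2^{1-d}}$. Here $U$ is the density of solutions of a system of multilinear inequalities modulo $1$. Thus it is enough to prove
\begin{equation}\label{eq:goal}
\int_{\R^r/\Z^r}U(\alpha\cdot\Gamma;P)^\theta\,d\alpha\ll_\epsilon P^{-dr+\epsilon}\qquad\text{for some }0<\theta<2^{1-d}.
\end{equation}
The deduction of the theorems from \eqref{eq:goal} is given in \S\ref{sec:circle}. The proof of \eqref{eq:goal} has three steps.

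The first step, in \S\ref{sec:prob}, takes place over $\R$. We show that a sum of $35d^2$ multilinear polynomials in independent random matrices lies in a ball of radius $\delta$ with probability $\ll\delta^{\dim W-\epsilon}$, where $W$ is the span of the values. Since the base field is now $\R$, we can restrict to block matrices even if $A$ is a division algebra. This isolates one monomial. We analyze it by following the trajectories of a set of vectors whose size is proportional to the size of the matrices.

The second step, in \S\ref{sec:mean}, shows that such a small ball estimate for an arbitrary multilinear map implies the bound in \eqref{eq:goal} with $\theta=d$. We compare $U$ at the scales $P$ and $P/L$, for a large constant $L$, and multiply the resulting inequalities along a tree of cubes. The product telescopes and leaves exactly $d$ factors, however large $r$ is.

The last step, in \S\ref{sec:diag}, lowers the exponent from $d$ to $2^{-d-1}$. A tensor of large geometric rank has a large diagonal restriction. Because the coefficients are central, diagonalizing the coefficient tensor diagonalizes $\Gamma$ on all algebras simultaneously. Restriction can only increase $U$, up to a constant, and $U$ is multiplicative in direct sums. H\"older's inequality then applies. For Theorem \ref{thm:B}, an additional argument deals with the trace.

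\subsection{Related work and further remarks}

\subsubsection{Systems of forms}
One can try to treat $f$ as a system of $r$ commutative polynomials. Birch's theorem, in the form given by Dietmann \cite{Die15} and Schindler \cite{Sch15}, asks that every form in the rational pencil have Birch rank greater than $(d-1)2^{d-1}r(r+1)$. For quadratic forms, Rydin Myerson \cite{RM18} showed that rank greater than $8r$ on the real pencil suffices. Kim and Yeon \cite{KY26} have recently reached $4r+1$ variables for smooth systems of quadrics.

No criterion that requires the rank to be at least proportional to $r$ can give Theorem \ref{thm:A}. Indeed, take $A=\Mat_n(\Q)$ and $R=1$, so that $r=n^2$. The $(1,1)$-entry of $f^{[d]}$ is singular wherever every $x_i$ has zero first row and column, so its Birch rank is less than $2sn$. Such a criterion therefore forces $s\gg n$. See \cite[\S1]{AGH24} for the corresponding computation for sums of squares. For matrix equations in few variables, where the difficulties are different, see for example \cite{BSW24}.

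\subsubsection{Word maps and small ball estimates}
Glazer and Hendel \cite[Theorem B]{GH19} proved that a sum of $O(d^4)$ generating noncommutative polynomials of degree at most $d$, in disjoint variables, defines a flat map to $\Mat_n$ whose fibers have rational singularities, for every $n$. Theorem \ref{thm:ball} is a real analytic relative of this result. Its proof uses a technique of Avni, Glazer and Larsen \cite[\S4]{AGL24}, who build on Larsen and Shalev \cite{LS12}. One writes the distance of a trajectory from the earlier ones as a product of independent factors, and bounds their negative moments. For Gaussian matrices the factorization is the classical Bartlett decomposition.

\subsubsection{Ranks of tensors}
The quantity $-\log U$ is an integral analog of analytic rank. Lemma \ref{lem:U} parallels the monotonicity and subadditivity proved over finite fields by Lovett \cite{Lov19}. The fact that large geometric rank forces a large diagonal restriction was proved in several settings by Chen and Ye \cite{CY25}. We need a simultaneous version with an explicit bound, which is Lemma \ref{lem:diag}. Iterating an averaging inequality over scales, as in \S\ref{sec:mean}, is familiar from height functions on spaces of lattices; see \cite{KKLM17}.

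\section{Preliminaries on multilinear maps}\label{sec:prelim}

We write $|\cdot|$ for the sup norm, $\|\cdot\|$ for the distance to the nearest integer vector, $[K]:=\{1,\ldots,K\}$ and $e(t):=e^{2\pi it}$. Estimates involving $\epsilon$ hold for every $\epsilon>0$, and the implied constants may depend on $\epsilon$.

Let $\Gamma:V^d\to W$ be $d$-linear. A \emph{restriction} of $\Gamma$ is a map
\[
(\Gamma\circ\iota)(u_1,\ldots,u_d):=\Gamma(\iota_1u_1,\ldots,\iota_du_d),
\]
where $\iota_t:V'\to V$ are linear maps, not necessarily injective. The \emph{direct sum} of two $d$-linear maps with the same target is $(\Gamma\oplus\Gamma')(h,h'):=\Gamma(h)+\Gamma'(h')$. The \emph{polarization} of a polynomial map $\varphi$ of degree at most $d$ is the $d$-linear map $\Delta_{h_1}\cdots\Delta_{h_d}\varphi$, where $\Delta_h\varphi(x)=\varphi(x+h)-\varphi(x)$.

For a real $d$-linear form $T$ on $\Z^N$ and $P\geq1$, define
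\[
U(T;P):=P^{-(d-1)N}\,\#\bigl\{H\in(\Z^N)^{d-1}:|H|\leq P,\ \|T(H,\cdot)\|\leq1/P\bigr\}.
\]
Here the linear form $T(H,\cdot)$ is identified with its vector of coefficients. Note that $U(T;P)$ depends only on the coefficients of $T$ modulo $1$, and that
\begin{equation}\label{eq:trivial}
P^{-(d-1)N}\leq U(T;P)\ll1.
\end{equation}

\begin{lem}\label{lem:U}
Fix $C\geq1$. The following hold, with constants depending only on $C$, $d$, the dimensions, and $\iota$.
\begin{enumerate}
\item For all real vectors $z$ and $y$, the number of $H\in(\Z^N)^{d-1}$ with $|H-z|\leq CP$ and $\|T(H,\cdot)-y\|\leq C/P$ is $\ll P^{(d-1)N}U(T;P)$.
\item If $\iota_t:\Z^{N'}\to\Z^N$ are linear and $1\leq Q\leq P$, then $U(T;P)\ll U(T\circ\iota;Q)$.
\item If the coefficients of $T-T'$ are at most $CP^{-d}$ in absolute value, then $U(T';P)\ll U(T;P)$.
\item $U(T\oplus T';P)=U(T;P)U(T';P)$. If $T$ and $T'$ have the same domain, then $U(T;P)U(T';P)\ll U(T-T';P)$.
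\end{enumerate}
\end{lem}

\begin{proof}
For Item (1), write $H=(h_1,\ldots,h_{d-1})$. Divide the set into $O(1)$ pieces, on each of which every $h_t$ lies in a cube of side $P$ and $T(H,\cdot)$ lies, modulo $1$, in a cube of side $2^{-d}/P$. Take one piece, and do the following for $t=1,\ldots,d-1$ in turn. For each value of the other variables, subtract one element of the fiber in the variable $h_t$ from all the elements of that fiber. This preserves cardinality and makes $|h_t|\leq P$. By linearity in $h_t$, it replaces the cube containing $T(H,\cdot)$ by a cube of twice the side, centered at $0$. The final set is counted by $U(T;P)$.

For Item (2), let $\lambda:\Z^N\to\R^N$ be linear and let $X:=\{h:|h|\leq P,\ \|\lambda(h)\|\leq\eta\}$. There are at least $Q^{N'}\#X$ pairs $(z,u)$ with $|u|\leq Q$ and $z+\iota_tu\in X$, and all of them have $|z|\ll P$. Hence some $z$ occurs with $\gg Q^{N'}P^{-N}\#X$ values of $u$. Subtracting one of these values from the others, we get
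\[
Q^{-N'}\#\{u:|u|\leq2Q,\ \|\lambda(\iota_tu)\|\leq2\eta\}\gg P^{-N}\#X.
\]
Apply this to $h_1,\ldots,h_{d-1}$ in turn. We obtain $\gg Q^{(d-1)N'}U(T;P)$ tuples $u$ with $|u|\leq2Q$ and $\|T(\iota_1u_1,\ldots,\iota_{d-1}u_{d-1},\cdot)\|\leq2^{d-1}/P$. Since $\iota_d$ is integral, they satisfy $\|(T\circ\iota)(u,\cdot)\|\ll1/Q$. Now use Item (1) for $T\circ\iota$.

Item (3) follows from Item (1). The equality in Item (4) is clear. The inequality follows from it and from Item (2), because $T-T'$ is a restriction of $T\oplus T'$.
\end{proof}

We next give the real counterpart. For a $d$-linear map $\Gamma$ between real coordinate spaces, set
\[
p_\Gamma(\delta):=\vol\{h=(h_1,\ldots,h_d):|h|\leq1,\ |\Gamma(h)|\leq\delta\}.
\]

\begin{defn}
$\Gamma$ is \emph{diffuse in} a real subspace $W$ if it takes values in $W$ and $p_\Gamma(\delta)\ll\delta^{\dim W-\epsilon}$ for $0<\delta\leq1$.
\end{defn}

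\begin{lem}\label{lem:real}~
\begin{enumerate}
\item For fixed $C$, we have $\vol\{h:|h|\leq C,\ |\Gamma(h)-y|\leq C\delta\}\ll p_\Gamma(\delta)$, uniformly in $y$ and $\delta$. In particular, diffuseness does not depend on the coordinates.
\item $p_\Gamma(\delta)\ll p_{\Gamma\circ\iota}(\delta)$ for every fixed real restriction.
\item If $\Gamma_j$ is diffuse in $W_j$, then $\bigoplus_j\Gamma_j$ is diffuse in $\sum_jW_j$.
\end{enumerate}
\end{lem}

\begin{proof}
For Item (1), divide the set into $O(1)$ pieces on which each $h_t$ lies in a cube of side $1$ and $\Gamma(h)$ lies in a cube of side $2^{-d}\delta$. Then recenter the $d$ variables one at a time, as in Lemma \ref{lem:U}(1).

For Item (2), let $\lambda$ be linear. By Fubini's theorem there is $z$ with
\[
\vol\{|u|\leq1:|\lambda(z+\iota_tu)|\leq\eta\}\gg\vol\{|h|\leq1:|\lambda(h)|\leq\eta\}.
\]
The left side is at most $\vol\{|u|\leq2:|\lambda(\iota_tu)|\leq2\eta\}$. Apply this to each variable, and then use Item (1).

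For Item (3) it suffices to treat two summands. A bounded part of the set $\{(y_1,y_2)\in W_1\times W_2:|y_1+y_2|\leq\delta\}$ is covered by $O(\delta^{-\dim(W_1\cap W_2)})$ balls of radius $\delta$. By Item (1), each ball contributes $\ll\delta^{\dim W_1+\dim W_2-\epsilon}$.
\end{proof}

Finally, we recall the basic properties of geometric rank (see \cite{KMZ20}). Every component of a Zariski closed cone contains $0$, so two closed cones satisfy $\codim(Z\cap Z')\leq\codim Z+\codim Z'$. In particular, for a linear subspace $E$,
\begin{equation}\label{eq:cone}
\codim Z\geq\codim_E(Z\cap E).
\end{equation}
For a $d$-linear form $c$ and $\sigma\in S_d$, write $c^\sigma(v_1,\ldots,v_d):=c(v_{\sigma(1)},\ldots,v_{\sigma(d)})$.

\begin{lem}\label{lem:grk}
We have $\grk(c^\sigma)=\grk(c)$ and $\grk(c+c')\leq\grk(c)+\grk(c')$. If $c$ is the polarization of a form $G$ of degree $d$, then $\grk(c)\geq\brk(G)$.
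\end{lem}

\begin{proof}
For the first claim it is enough to exchange the last two variables. When $v_1,\ldots,v_{d-2}$ are fixed, the left and right kernels of the resulting bilinear form have equal dimension. So the two varieties have fibers of equal dimension over the same base. The second claim follows by intersecting cones. For the third, apply \eqref{eq:cone} to the diagonal, where $c(x,\ldots,x,\cdot)=(d-1)!\,\nabla G(x)$.
\end{proof}

\section{Probability bounds for multilinear polynomials}\label{sec:prob}

In this section $\cA=\Mat_n(\D)$, where $\D$ is $\R$, $\C$ or the Hamilton quaternions, and $Z$ is the center of $\cA$. We regard $\D^n$ as a right $\D$-vector space. A \emph{multilinear polynomial} is an expression $g=\sum_{\sigma\in S_d}a_\sigma y_{\sigma(1)}\cdots y_{\sigma(d)}$. For the rest of the paper,
\[
m:=35d^2.
\]

\begin{thm}\label{thm:ball}
Let $W$ be $\cA$ or $\cA^0$. Let $g_1,\ldots,g_m$ be non-zero multilinear polynomials with coefficients in $Z$, such that the values of each $g_j$ on $\cA$ span $W$. Then $g_1\oplus\cdots\oplus g_m$ is diffuse in $W$.
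\end{thm}

We first treat a single product of rectangular matrices. A matrix over $\D$ is \emph{Gaussian} if its real coordinates are independent standard normal variables.

\begin{lem}\label{lem:chain}
Let $1\leq a,a'\leq q$. Let $\sY_1,\ldots,\sY_d$ be independent Gaussian matrices over $\D$, where $\sY_1$ is $a\times2q$, $\sY_d$ is $2q\times a'$, and the others are $2q\times2q$. Then $\sY_1\cdots\sY_d$ has a bounded density.
\end{lem}

\begin{proof}
Let $\nu:=\dim_\R\D$. We follow the standard basis vectors of $\D^{a'}$ as $\sY_d,\ldots,\sY_2$ are applied. For $2\leq t\leq d$, Gram--Schmidt gives $\sY_t\cdots\sY_d=\sQ_t\sT_t$ almost surely, where $\sQ_t$ has orthonormal columns and $\sT_t$ is upper triangular with positive real diagonal. The $i$-th diagonal entry of $\sT_t$ is the distance of the $i$-th column from the span of the preceding columns.

For a Gaussian $2q\times a'$ matrix these distances are independent, and the $i$-th has the $\chi$-distribution with $\nu(2q-i+1)$ degrees of freedom. Moreover, $\sY_{t-1}\sQ_t$ is Gaussian and independent of $\sY_t,\ldots,\sY_d$. By induction, the diagonal entries $\rho_1,\ldots,\rho_{a'}$ of $\sT_2$ are independent, and $\rho_i$ is a product of $d-1$ independent $\chi$-variables with $\nu(2q-i+1)$ degrees of freedom.

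Given $\sY_2,\ldots,\sY_d$, the matrix $\sY_1\cdots\sY_d=(\sY_1\sQ_2)\sT_2$ is a Gaussian $a\times a'$ matrix multiplied by $\sT_2$. Its conditional density is therefore at most $\prod_i\rho_i^{-\nu a}$. This has finite expectation, since $\nu a<\nu(2q-i+1)$ for all $i\leq a'$.
\end{proof}

Assume now that $n\geq2d$, and let $q:=\lfloor n/2d\rfloor$. A pair of subspaces $V\subseteq V'\subseteq\D^n$ is \emph{admissible} if both $\dim V$ and $\codim V'$ lie in $[q]$. Set
\[
\fn(V,V'):=\{x\in\cA:x\D^n\subseteq V,\ xV'=0\}\subseteq\cA^0.
\]

\begin{lem}\label{lem:block}
Let $(V,V')$ be admissible. Every non-zero multilinear polynomial $g$ has a restriction that is diffuse in $\fn(V,V')$.
\end{lem}

\begin{proof}
After relabeling, the coefficient of $y_1\cdots y_d$ in $g$ is non-zero. Since $2dq\leq n$, there is a decomposition $\D^n=V_0\oplus\cdots\oplus V_d\oplus V_*$ in which $V_0=V$, the spaces $V_1,\ldots,V_{d-1}$ have dimension $2q$, and the summands other than $V_d$ add up to $V'$. Restrict $y_t$ to the block $\Hom(V_t,V_{t-1})$, by means of the projection of $\cA$ onto this block. Then $y_ty_{t'}=0$ unless $t'=t+1$. Hence $g$ restricts to a non-zero multiple of $y_1\cdots y_d\in\Hom(V_d,V_0)=\fn(V,V')$. Lebesgue measure on a bounded set is dominated by a multiple of Gaussian measure, so the claim follows from Lemma \ref{lem:chain}.
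\end{proof}

\begin{lem}\label{lem:span}
$\cA^0$ is a sum of at most $32d^2+4d$ spaces $\fn(V,V')$ with $(V,V')$ admissible.
\end{lem}

\begin{proof}
Let $\ell:=\lceil n/q\rceil$, so that $4\leq\ell\leq4d$. Write $\D^n=E_1\oplus\cdots\oplus E_\ell$, where $\dim E_i=q$ for $i<\ell$ and $1\leq\dim E_\ell\leq q$. Choose surjections $\pi_i:E_1\to E_i$ for $2\leq i\leq\ell$. Choose also $u,u'$ generating $\End(E_1)$ as a $Z$-algebra. Such a pair exists because generation is a Zariski open condition that can be met over the algebraic closure. Let $\mathcal V$ consist of the $E_i$ and the graphs of $\pi_2,\ldots,\pi_\ell,\pi_2u,\pi_2u'$. These are at most $2\ell+1$ non-zero subspaces of dimension at most $q$.

Suppose that $\beta\in\cA$ preserves every member of $\mathcal V$. Then $\beta$ is block diagonal, with blocks $\beta_i$ satisfying $\beta_i\pi_i=\pi_i\beta_1$. Since $\pi_2$ is invertible, the last two graphs show that $\beta_1$ commutes with $u$ and $u'$. Thus $\beta_1\in Z$, and the surjectivity of the $\pi_i$ gives $\beta\in Z$.

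Write each $V\in\mathcal V$ as an intersection of at most $\ell$ subspaces $V'$ with $(V,V')$ admissible. This gives at most $\ell(2\ell+1)\leq32d^2+4d$ pairs. Under the non-degenerate pairing $\operatorname{Re}\tr(\beta x)$, an element $\beta$ annihilates $\fn(V,V')$ if and only if $\beta V\subseteq V'$. So the annihilator of the sum of these spaces is contained in $Z$. Since $\cA^0$ has real codimension $\dim_\R Z$, the sum is $\cA^0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ball}]
By Lemma \ref{lem:real}, it suffices to find restrictions of the $g_j$ that are diffuse in subspaces $W_j$ with $\sum_jW_j=W$. Any $g_j$ that is not needed is restricted to $0$.

Let $a=g_j(a_1,\ldots,a_d)\neq0$. The restriction $y_t=z_ta_t$, with $z_t\in Z$, is $z_1\cdots z_d\,a$. It is diffuse in $Za$ by Markov's inequality, since $|z|^{\epsilon-\dim_\R Z}$ is locally integrable on $Z$.

If $n<2d$, then $\dim_ZW\leq4n^2<m$. We choose such lines for $g_1,g_2,\ldots$ in turn, each outside the span of the previous ones, until they span $W$. If $n\geq2d$, then Lemmas \ref{lem:block} and \ref{lem:span} produce $\cA^0$ from at most $32d^2+4d<m$ of the polynomials. When $W=\cA$, we add a line $Za$, where $a\notin\cA^0$ is a value of $g_m$.
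\end{proof}

\section{A mean value theorem for multilinear maps}\label{sec:mean}

We now pass from real small ball estimates to estimates over $\Z$. In this section $\Gamma:(\Z^N)^d\to\Z^r$ is an arbitrary $d$-linear map.

\begin{thm}\label{thm:mean}
If $\Gamma$ is diffuse in $\R^r$, then
\[
\int_{\R^r/\Z^r}U(\alpha\cdot\Gamma;P)^d\,d\alpha\ll P^{-dr+\epsilon}.
\]
\end{thm}

The following lemma compares two scales.

\begin{lem}\label{lem:step}
Let $L$ be an integer with $1\leq L\leq P$, and let $\alpha_0\in\R^r$. Then
\[
\int_{[0,1]^r}U\bigl((\alpha_0+LP^{-d}\beta)\cdot\Gamma;P\bigr)\,d\beta\ll p_\Gamma(1/L)\,U(\alpha_0\cdot\Gamma;P/L),
\]
where the implied constant depends only on $\Gamma$.
\end{lem}

\begin{proof}
Set $Q:=P/L$. For $x\in[-1,1]^{(d-1)N}$, let $\Theta_x:\R^r\to\R^N$ be the map $\beta\mapsto\beta\cdot\Gamma(x,\cdot)$. For $c>0$, let
\[
\omega_c(x):=\vol\{\beta:|\beta|\leq1,\ |\Theta_x\beta|\leq c/L\}.
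\]
The integral in the lemma equals $P^{-(d-1)N}\sum_{|H|\leq P}\vol(E_H)$, where
\[
E_H:=\bigl\{\beta\in[0,1]^r:\|\alpha_0\cdot\Gamma(H,\cdot)+Q^{-1}\Theta_{H/P}\beta\|\leq1/P\bigr\}.
\]
If $E_H$ is non-empty, then
\begin{equation}\label{eq:coarse}
\|\alpha_0\cdot\Gamma(H,\cdot)\|\ll1/Q.
\end{equation}
For a fixed $H$, only $O(1)$ integer vectors can be the nearest one in the definition of $E_H$. Two points $\beta,\beta'\in E_H$ with the same nearest vector satisfy $|\Theta_{H/P}(\beta-\beta')|\leq2/L$. Therefore $\vol(E_H)\ll\omega_2(H/P)$.

Divide $[-1,1]^{(d-1)N}$ into cubes of side $1/L$. There is $c$, depending only on $\Gamma$, such that $\omega_2(x')\leq\omega_c(x)$ whenever $x$ and $x'$ lie in the same cube. By Lemma \ref{lem:U}(1) at scale $Q$, the number of $H$ that satisfy \eqref{eq:coarse} and have $H/P$ in a given cube is $\ll Q^{(d-1)N}U(\alpha_0\cdot\Gamma;Q)$. Summing over the cubes, we find that the integral in the lemma is
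\[
\ll U(\alpha_0\cdot\Gamma;Q)\int_{|x|\leq1}\omega_c(x)\,dx.
\]
Finally, $\Theta_x$ is the transpose of $h\mapsto\Gamma(x,h)$, so these two maps have the same non-zero singular values $s_i$. Hence, uniformly in $x$ and $L$,
\[
\omega_c(x)\asymp\prod_i\min\Bigl\{1,\frac1{Ls_i}\Bigr\}\asymp\vol\{h\in\R^N:|h|\leq1,\ |\Gamma(x,h)|\leq1/L\}.
\]
The integral of the right side over $x$ is $p_\Gamma(1/L)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mean}]
Fix $\epsilon>0$, let $L\geq2$ be an integer to be chosen, and put $P_j:=L^{j/d}$. A \emph{cube of generation $j$} is one of the $L^{jr}$ half-open cubes of side $L^{-j}=P_j^{-d}$ that tile $[0,1)^r$. For such a cube $I$, let
\[
v(I):=\sup_{\alpha\in I}U(\alpha\cdot\Gamma;P_j)>0.
\]
By Lemma \ref{lem:U}(3), $v(I)\ll U(\alpha\cdot\Gamma;P_j)$ for every $\alpha\in I$, uniformly in $L$.

Let $j\geq d$, let $J$ be a cube of generation $j-1$, and let $J^*\supseteq J$ be the cube of generation $j-d$. Apply Lemma \ref{lem:step} with $P=P_j$ and with $\alpha_0$ the lowest corner of $J$. Since $P_j/L=P_{j-d}$ and $J$ contains $L^r$ cubes $I$ of generation $j$, we get
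\begin{equation}\label{eq:tree}
\sum_{I\subseteq J}\frac{v(I)}{v(J^*)}\ll L^rp_\Gamma(1/L)\ll L^{\epsilon}.
\end{equation}
The constants here do not depend on $L$. Fix $L$ so large that the left side of \eqref{eq:tree} is always at most $L^{2\epsilon}$. From now on, constants may depend on $L$.

We may assume that $P\geq L$. Let $\tau\geq d$ be maximal with $P_\tau\leq P$, so that $L^\tau\asymp P^d$. For a cube $I$ of generation $\tau$, denote by $I_j$ the cube of generation $j$ containing it. Applying \eqref{eq:tree} for $j=\tau,\tau-1,\ldots,d$ gives
\[
\sum_I\prod_{j=d}^{\tau}\frac{v(I_j)}{v(I_{j-d})}\leq L^{(d-1)r}L^{2\epsilon\tau}\ll P^{2d\epsilon}.
\]
The product equals
\[
\frac{v(I_{\tau-d+1})\cdots v(I_\tau)}{v(I_0)\cdots v(I_{d-1})}.
\]
Its denominator is $O(1)$ by \eqref{eq:trivial}. By Lemma \ref{lem:U}(2), each of the $d$ factors in its numerator is $\gg\sup_{\alpha\in I}U(\alpha\cdot\Gamma;P)$. Each $I$ has volume $\asymp P^{-dr}$, so the integral in the theorem is $\ll P^{-dr+2d\epsilon}$.
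\end{proof}

\section{Diagonal restrictions and fractional moments}\label{sec:diag}

In this section we establish \eqref{eq:goal} in the settings of Theorems \ref{thm:A} and \ref{thm:B}. Set
\[
k:=d\,2^{d+1},\qquad\kappa:=d/k=2^{-d-1}.
\]
Note that $km=70d^32^d$. Suppose that $\Gamma:V^d\to W$ is a $d$-linear map of $\Q$-vector spaces, integral with respect to lattices $\Lambda_V$ and $\Lambda_W$. We then define $U(\alpha\cdot\Gamma;P)$ using a basis of $\Lambda_V$, for $\alpha$ in the torus $\T:=\Hom(\Lambda_W,\R/\Z)$. All tori carry their Haar probability measures.

\begin{lem}\label{lem:Holder}
Let $W'\subseteq W$ be a subspace. Suppose that a restriction of $\Gamma$, defined over $\Q$, is a direct sum of $k$ maps defined over $\Q$, each diffuse in $W'_\R$. Then there are functions $\Psi_P\geq0$ on $\T$, depending only on the restriction of $\alpha$ to $\Lambda_W\cap W'$, such that
\[
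U(\alpha\cdot\Gamma;P)^\kappa\ll\Psi_P(\alpha)\qquad\text{and}\qquad\int_\T\Psi_P\ll P^{-d\dim W'+\epsilon}.
\]
\end{lem}

\begin{proof}
Choose bases in the domains of the summands $\Gamma^{(1)},\ldots,\Gamma^{(k)}$. After multiplying the maps $\iota_t$ by an integer, we may assume that they are integral. Then each $\Gamma^{(l)}$ takes values in $\Lambda_W\cap W'$. Put $\Psi_P(\alpha):=\prod_lU(\alpha\cdot\Gamma^{(l)};P)^{d/k}$. The first bound follows from Items (2) and (4) of Lemma \ref{lem:U}. The second follows from H\"older's inequality and Theorem \ref{thm:mean}, applied on the quotient torus $\Hom(\Lambda_W\cap W',\R/\Z)$.
\end{proof}

The required restrictions come from the next lemma, which does not involve $A$.

\begin{lem}\label{lem:diag}
Let $\cC$ be an $F$-vector space of $d$-linear forms on $F^s$. For $j\in[K]$, let $\xi_j\in\cC$ and let $\cC_j\subseteq\cC$ be a subspace. Suppose that, for every $j$, every form in $\xi_j+\cC_j\otimes\overline F$ has geometric rank greater than $K^{d-1}\dim\cC$. Then there are vectors $v_{t,j}\in F^s$, for $t\in[d]$ and $j\in[K]$, such that:
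\begin{enumerate}
\item $c(v_{1,j_1},\ldots,v_{d,j_d})=0$ for all $c\in\cC$, unless $j_1=\cdots=j_d$.
\item $c(v_{1,j},\ldots,v_{d,j})=0$ for all $c\in\cC_j$, and $\xi_j(v_{1,j},\ldots,v_{d,j})\neq0$.
\end{enumerate}
\end{lem}

\begin{proof}
For an array $v=(v_{t,i})_{t<d,\,i\in[K]}$ over $\overline F$ and $J=(j_1,\ldots,j_{d-1})\in[K]^{d-1}$, write $v_J:=(v_{1,j_1},\ldots,v_{d-1,j_{d-1}})$. Call $v$ \emph{$j$-bad} if
\begin{equation}\label{eq:bad}
\sum_Jc_J(v_J,\cdot)=0
\end{equation}
for some forms $c_J\in\cC\otimes\overline F$ with $c_{(j,\ldots,j)}\in\xi_j+\cC_j\otimes\overline F$. The possible families $(c_J)$ form an affine space of dimension at most $K^{d-1}\dim\cC$.

For a fixed family, \eqref{eq:bad} defines a closed cone. On the subspace where $v_{t,i}=0$ for all $i\neq j$, only the term $J=(j,\ldots,j)$ remains. By \eqref{eq:cone}, the cone has codimension at least $\grk(c_{(j,\ldots,j)})>K^{d-1}\dim\cC$. It follows that the $j$-bad arrays lie in a proper closed subset.

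Since $F$ is infinite, there is an array over $F$ that is not $j$-bad for any $j$. For this array, the linear form $\xi_j(v_{(j,\ldots,j)},\cdot)$ lies outside the span of the forms $c(v_J,\cdot)$, for $c\in\cC$ and $J\neq(j,\ldots,j)$, together with the forms $c(v_{(j,\ldots,j)},\cdot)$, for $c\in\cC_j$. Choose $v_{d,j}\in F^s$ on which this span vanishes and $\xi_j(v_{(j,\ldots,j)},\cdot)$ does not.
\end{proof}

Let $\Gamma:(A^s)^d\to A$ be the polarization of a polynomial whose degree $d$ part has coefficient tensor $c$. Since $F$ is central, for $v_t\in F^s$ and $y_t\in A$ we have
\begin{equation}\label{eq:polar}
\Gamma(v_1y_1,\ldots,v_dy_d)=\sum_{\sigma\in S_d}c^\sigma(v_1,\ldots,v_d)\,y_{\sigma(1)}\cdots y_{\sigma(d)}.
\end{equation}
Given vectors as in Lemma \ref{lem:diag}, define $\iota_t:A^K\to A^s$ by $\iota_t(y):=\sum_jv_{t,j}y_j$. If $\cC$ contains all the $c^\sigma$, then Item (1) of the lemma gives
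\begin{equation}\label{eq:blocks}
\Gamma\circ\iota=\bigoplus_{j\in[K]}g_j,\qquad g_j:=\sum_{\sigma\in S_d}c^\sigma(v_{1,j},\ldots,v_{d,j})\,y_{\sigma(1)}\cdots y_{\sigma(d)}.
\end{equation}

\subsection{Polynomials with a commutative image of large rank}

\begin{prop}\label{prop:A}
Let $f_1,\ldots,f_R$ be noncommutative polynomials of degree $d$ over $F$ with $\brk(\overline{f_1},\ldots,\overline{f_R})\geq C(d)R^d$. Let $\Gamma$ be the polarization of $f:A^s\to A^R$. For any lattices in $A^s$ and $A^R$ with respect to which $\Gamma$ is integral,
\[
\int_\T U(\alpha\cdot\Gamma;P)^\kappa\,d\alpha\ll P^{-dR\dim_\Q A+\epsilon}.
\]
\end{prop}

\begin{proof}
Let $c_i$ be the coefficient tensor of $f_i^{[d]}$. Then $c_i^{\mathrm{sym}}:=\sum_\sigma c_i^\sigma$ is the polarization of $\overline{f_i}$. Let $\cC$ be the span of all the $c_i^\sigma$, so that $\dim\cC\leq d!R$. Put $K:=kmR$, and choose a map $j\mapsto i(j)$ from $[K]$ to $[R]$ with fibers of size $km$. Let $\xi_j:=c_{i(j)}^{\mathrm{sym}}$, and let $\cC_j$ be the span of the $c_i^\sigma$ with $i\neq i(j)$.

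If $c\in\xi_j+\cC_j\otimes\overline F$, then $\sum_\sigma c^\sigma$ is the polarization of a linear combination of the $\overline{f_i}$ in which $\overline{f_{i(j)}}$ has coefficient $d!$. By Lemma \ref{lem:grk},
\[
\grk(c)\geq\frac{C(d)R^d}{d!}>d!R\,K^{d-1}.
\]
So Lemma \ref{lem:diag} applies. By \eqref{eq:blocks}, $\Gamma\circ\iota$ is a direct sum of $K$ maps $A^d\to A^R$. The $j$-th map vanishes in all coordinates except $i(j)$. In that coordinate it is a multilinear polynomial $g_j$ with
\[
g_j(1,\ldots,1)=\xi_j(v_{1,j},\ldots,v_{d,j})\in F^\times.
\]

The algebra $A_\R$ is a product of simple real algebras $\cA$, and $F$ embeds in the center of each. Since $g_j(y,1,\ldots,1)=g_j(1,\ldots,1)y$, the values of $g_j$ span each $\cA$. Divide $[K]$ into $k$ groups, each containing $m$ indices from every fiber of $j\mapsto i(j)$. By Theorem \ref{thm:ball} and Lemma \ref{lem:real}(3), the direct sum over each group is diffuse in $A_\R^R$. Lemma \ref{lem:Holder} now gives the result.
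\end{proof}

\subsection{Forms of large geometric rank}

Here the polynomials $g_j$ may have only traceless values even though $f$ does not. We therefore need separate information about the trace of $f$.

\begin{lem}\label{lem:trace}
Let $f$ be a form of degree $d$ that is not a sum of commutators, and let $A$ be central simple of degree $n$. Then the commutative form $G:=\trd\circ f$ on $A^s\cong F^{sn^2}$ satisfies $\brk(G)\geq\lfloor n/d\rfloor$.
\end{lem}

\begin{proof}
We may extend scalars and take $A=\Mat_n(\overline F)$. Let $c$ be the coefficient tensor of $f$, and let $c^{\mathrm{cyc}}$ be the sum of the $c^\sigma$ over the $d$ cyclic rotations $\sigma$. A monomial differs from each of its rotations by a commutator, so $c^{\mathrm{cyc}}\neq0$.

In \eqref{eq:polar}, take for $y_t$ the matrix unit $E_{t,t+1}\in\Mat_d(\overline F)$, with indices modulo $d$. The trace of the right side is then $c^{\mathrm{cyc}}(v_1,\ldots,v_d)$. Thus $\tr\circ f$ is non-zero on $\Mat_d(\overline F)^s$. Consequently, the restriction of $G$ to tuples of block diagonal matrices, with $\lfloor n/d\rfloor$ blocks of size $d$, is a sum of $\lfloor n/d\rfloor$ non-zero forms in disjoint variables. This restriction has Birch rank at least $\lfloor n/d\rfloor$, and by \eqref{eq:cone} so does $G$.
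\end{proof}

\begin{prop}\label{prop:B}
Let $f$ and $A$ be as in Theorem \ref{thm:B}, let $W$ be the target specified there, and let $\Gamma:(\Lambda^s)^d\to\Lambda_W$ be the polarization of $f$. Then
\[
\int_\T U(\alpha\cdot\Gamma;P)^{3\kappa}\,d\alpha\ll P^{-d\dim_\Q W+\epsilon}.
\]
\end{prop}

\begin{proof}
Let $c$ be the coefficient tensor of $f$. Apply Lemma \ref{lem:diag} with $\cC$ the span of the $c^\sigma$, with $K=2km$, $\xi_j=c$ and $\cC_j=0$. This is allowed because $C(d)>d!K^{d-1}$. We obtain \eqref{eq:blocks} with all $g_j\neq0$.

The values of each $g_j$ span either $A$ or $A^0$. To see this, note that by multilinearity the span commutes with extension of scalars, so we may work in $\Mat_n(\overline F)$. Substituting $E_{1,2},\ldots,E_{d,d+1}$ in a suitable order gives a non-zero multiple of $E_{1,d+1}$, and the conjugates of this matrix span the traceless matrices.

Hence $km$ of the $g_j$ have the same span $W'$, where $A^0\subseteq W'\subseteq W$. Discard the others, and divide these into $k$ groups of size $m$. By Theorem \ref{thm:ball}, applied at each infinite place of $F$, the sum over each group is diffuse in $W'_\R$. Let $\Psi_P$ be given by Lemma \ref{lem:Holder}. If $W'=W$, we are done by \eqref{eq:trivial}.

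It remains to treat the case $W=A$ and $W'=A^0$. Let $\T'\subseteq\T$ be the annihilator of $\Lambda\cap A^0$. Then $\Psi_P$ is $\T'$-invariant, and $\T'=\Hom(\trd(\Lambda),\R/\Z)$. The map $\trd\circ\Gamma$ is the polarization of $G=\trd\circ f$, and $\brk(G)\geq C(d)$ by Lemma \ref{lem:trace}. Apply Proposition \ref{prop:A} to a noncommutative lift of $G$, with $F$ as the algebra. This gives
\begin{equation}\label{eq:central}
\int_{\T'}U(z\cdot\Gamma;P)^\kappa\,dz\ll P^{-d[F:\Q]+\epsilon}.
\end{equation}

For $\alpha\in\T$ and $\lambda>0$, let $E:=\{z\in\T':U((\alpha+z)\cdot\Gamma;P)\geq\lambda\}$. If $z,z_0\in E$, then $U((z-z_0)\cdot\Gamma;P)\gg\lambda^2$ by Lemma \ref{lem:U}(4). By \eqref{eq:central}, the measure of $E$ is therefore $\ll\lambda^{-2\kappa}P^{-d[F:\Q]+\epsilon}$. By \eqref{eq:trivial}, only $O(\log2P)$ dyadic values of $\lambda$ are needed, so
\[
\int_{\T'}U((\alpha+z)\cdot\Gamma;P)^{2\kappa}\,dz\ll P^{-d[F:\Q]+\epsilon},
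\]
uniformly in $\alpha$. Thus
\[
\int_\T U(\alpha\cdot\Gamma;P)^{3\kappa}d\alpha\ll\int_\T\Psi_P(\alpha)\int_{\T'}U((\alpha+z)\cdot\Gamma;P)^{2\kappa}\,dz\,d\alpha\ll P^{-d\dim_\Q A^0-d[F:\Q]+\epsilon}.
\]
Since $\dim_\Q A^0+[F:\Q]=\dim_\Q A$, this is the required bound.
\end{proof}

\section{The asymptotic formula and the Hasse principle}\label{sec:circle}

In this section we prove Theorems \ref{thm:A} and \ref{thm:B} and Corollary \ref{cor:Hasse}. Definition \ref{def:HL} makes sense for any polynomial map $\varphi:\Z^N\to\Z^r$ of degree $d$ with integer coefficients, with $\Omega=x_0+M\Z^N$. The argument below follows the usual pattern of \cite{Bir62}, with \eqref{eq:goal} as the input on the minor arcs.

\begin{prop}\label{prop:circle}
Let $\Gamma$ be the polarization of such a map $\varphi$. If \eqref{eq:goal} holds, then $\varphi$ satisfies the Hardy--Littlewood formula.
\end{prop}

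\begin{proof}
Let $\T=\R^r/\Z^r$ and $S(\alpha):=\sum_{x\in\Omega}w(x/P)e(\alpha\cdot\varphi(x))$, so that
\[
\cN(P,b)=\int_\T S(\alpha)e(-\alpha\cdot b)\,d\alpha.
\]
Expand $w$ as a Fourier integral, and expand the indicator function of $\Omega$ in additive characters. This writes $S(\alpha)$ as a superposition, of bounded total mass, of sums of $e(\alpha\cdot\varphi(x)+\text{linear})$ over a box of side $O(P)$. Weyl differencing $d-1$ times, as in \cite[Lemma 2.1]{Bir62}, bounds the $2^{d-1}$-th power of the absolute value of each such sum by a constant times
\[
P^{(2^{d-1}-d)N}\sum_{|H|\ll P}\ \prod_{i=1}^N\min\bigl\{P,\|\alpha\cdot\Gamma(H,e_i)\|^{-1}\bigr\},
\]
where $e_1,\ldots,e_N$ is the standard basis. Divide $\R^N/\Z^N$ into cubes of side $1/\lceil P\rceil$, and apply Lemma \ref{lem:U}(1) to each cube. The last sum is then $\ll P^{(d-1)N}U(\alpha\cdot\Gamma;P)(P\log2P)^N$. Therefore
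\begin{equation}\label{eq:Weyl}
|S(\alpha)|\ll P^{N+\epsilon}U(\alpha\cdot\Gamma;P)^{2^{1-d}}.
\end{equation}

\emph{The minor arcs.} For $1\leq X\leq P$, let $\fM(X)\subseteq\T$ be the set of points $a/q+\gamma P^{-d}$ with $a\in\Z^r$, $1\leq q\leq X$ and $|\gamma|\leq X$. We claim that
\begin{equation}\label{eq:sup}
U(\alpha\cdot\Gamma;P)\ll P^\epsilon X^{-1/r}\qquad\text{for }\alpha\notin\fM(X).
\end{equation}
The values of $\Gamma$ span $\R^r$. Otherwise, Lemma \ref{lem:U}(3) would give $U\gg1$ on the $P^{-d}$-neighborhood of a subtorus of positive dimension, contradicting \eqref{eq:goal}. Fix linearly independent values $\zeta_1,\ldots,\zeta_r$ of $\Gamma$ at integer points. Let $Y:=c_0X^{1/r}$, where $c_0>0$ is a small constant. We may assume that $Y\geq1$.

By Dirichlet's theorem, there are reduced fractions $a_i/q_i$ with $q_i\leq P^d/Y$ and $|\alpha\cdot\zeta_i-a_i/q_i|\leq Y/(q_iP^d)$. If all $q_i\leq Y$, then $\alpha$ is within $O(YP^{-d})$ of a rational point with denominator $O(Y^r)$. For small $c_0$ this puts $\alpha$ in $\fM(X)$. So $q_i>Y$ for some $i$.

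Write $\vartheta:=\alpha\cdot\zeta_i$. The form $\vartheta u_1\cdots u_d$ on $\Z$ is an integral restriction of $\alpha\cdot\Gamma$. Since $|\vartheta-a_i/q_i|\leq q_i^{-2}$, any $q_i$ consecutive integers contain $O(q_i/P+1)$ solutions $l$ of $\|\vartheta l\|\leq1/P$. Lemma \ref{lem:U}(2) and the divisor bound for $l=u_1\cdots u_{d-1}$ now give
\[
U(\alpha\cdot\Gamma;P)\ll P^{-1}+P^{1-d+\epsilon}\Bigl(\frac{P^{d-1}}{q_i}+1\Bigr)\Bigl(\frac{q_i}P+1\Bigr)\ll\frac{P^\epsilon}Y,
\]
where the first term accounts for $l=0$. This proves \eqref{eq:sup}.

Set $\eta:=(2^{1-d}-\theta)/2r$. By \eqref{eq:goal}, \eqref{eq:Weyl} and \eqref{eq:sup},
\begin{equation}\label{eq:minor}
\int_{\T\smallsetminus\fM(X)}|S(\alpha)|\,d\alpha\ll P^{N-dr+\epsilon}X^{-2\eta}.
\end{equation}

\emph{The major arcs.} From now on $P=X^{2r+4}$, and $X$ is large. The arcs of $\fM(2X)$ around distinct rational points are then disjoint, and their total measure is $O(X^{2r+1}P^{-dr})$. Define
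\[
S_{a/q}:=(qM)^{-N}\sum_{x\in\Omega/qM\Z^N}e\bigl(a\cdot\varphi(x)/q\bigr),\qquad I(\gamma):=\int w(x)e\bigl(\gamma\cdot\varphi^{[d]}(x)\bigr)dx.
\]
Split $S(\alpha)$ into residue classes modulo $qM$, and compare each resulting sum with an integral. For $q,|\gamma|\leq2X$ this gives
\begin{equation}\label{eq:major}
S(a/q+\gamma P^{-d})=P^NS_{a/q}I(\gamma)+O(X^2P^{N-1}).
\end{equation}
The error term contributes $O(P^{N-dr}/X)$ to an integral over $\fM(2X)$. Let
\[
\Sigma(X):=\sum_{a/q:\,q\leq X}|S_{a/q}|\int_{|\gamma|\leq X}|I(\gamma)|\,d\gamma,
\]
where $a/q$ runs over $\Q^r/\Z^r$ in lowest terms. By \eqref{eq:major} and \eqref{eq:minor},
\[
\Sigma(2X)-\Sigma(X)=P^{dr-N}\int_{\fM(2X)\smallsetminus\fM(X)}|S(\alpha)|\,d\alpha+O(1/X)\ll X^{-\eta}.
\]
The left side does not involve $P$. Summing over dyadic values, we see that $\Sigma(\infty)$ is finite and that $\Sigma(\infty)-\Sigma(X)\ll X^{-\eta}$. Since $S_0=M^{-N}\neq0$, the function $I$ is integrable. Applying the same bound to a weight with $I(0)\neq0$ shows that $\sum|S_{a/q}|<\infty$. Using \eqref{eq:minor} and \eqref{eq:major} once more, we get, uniformly in $b$,
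\[
P^{dr-N}\cN(P,b)=\sum_{a/q}S_{a/q}e(-a\cdot b/q)\int_{\R^r}I(\gamma)e(-\gamma\cdot b/P^d)\,d\gamma+O(P^{-\eta/(2r+4)}).
\]

By Fourier inversion, the continuous density $\fI$ exists, and the integral equals $\fI(b/P^d)$. By the Chinese remainder theorem, the series is an absolutely convergent Euler product. By orthogonality of characters, the terms of the $p$-th factor with $q\mid p^j$ add up to $p^{jr}\mu_p\{x\in\Omega_p:\varphi(x)\equiv b\bmod p^j\}$. So this factor is $\fS_p(b)$.
\end{proof}

\subsection{Proof of Theorems \ref{thm:A} and \ref{thm:B}}

\begin{proof}
In $\Z$-bases of $\Lambda^s$ and $\Lambda_W$, the map $f$ has integer coefficients. Proposition \ref{prop:A} gives \eqref{eq:goal} with $\theta=\kappa$, and Proposition \ref{prop:B} gives it with $\theta=3\kappa$. Since $3\kappa<2^{1-d}$, both theorems follow from Proposition \ref{prop:circle}.
\end{proof}

\subsection{Proof of Corollary \ref{cor:Hasse}}

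\begin{proof}
By the implicit function theorem, $\fS_p(0)>0$ if $\Omega_p$ meets $\mathcal X(\Q_p)$. Likewise, $\fI(0)>0$ if $w\geq0$ is positive at a point of $\mathcal X(\R)$. If these conditions hold at all places, then Theorem \ref{thm:A} gives $\cN(P,0)\gg P^{N-dr}$ for large $P$.

For Item (1), suppose that $\mathcal X$ has points over $\R$ and over every $\Q_p$. Let $x_\infty\in\mathcal X(\R)$, and let $x_p\in\mathcal X(\Q_p)$ for $p$ in a finite set $S$ of primes. The variety $\mathcal X$ is invariant under scaling. After multiplying all of these points by one integer, we may therefore assume that the $x_p$ are integral. Let $M$ be a high power of $\prod_{p\in S}p$, and choose $\Omega$ with $x_p\in\Omega_p$ for $p\in S$. For $p\notin S$, the set $\Omega_p=\Lambda^s\otimes\Z_p$ meets $\mathcal X(\Q_p)$, again by scaling.

Take $w\geq0$ supported near $x_\infty$, with $w(x_\infty)>0$, and take a large integer $P\equiv1\bmod M$. We obtain a zero $x\in\Omega$ of $f$ such that $x/P$ is close to $x_\infty$ and to every $x_p$ with $p\in S$. Surjectivity of the differential is an open condition, so $x/P\in\mathcal X(\Q)$.

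For Item (2), let $v$ be a place of $\Q$, and let $x\in(F\otimes\Q_v)^s$ be a non-singular common zero of the $\overline{f_i}$. The coordinates of $x$ are central in $A\otimes\Q_v$. Hence $f(x)=0$, and the differential of $f$ at $x$ is
\[
H\mapsto\Bigl(\sum_l\frac{\partial\overline{f_i}}{\partial x_l}(x)H_l\Bigr)_{i\in[R]},
\]
which is surjective. Thus $x\in\mathcal X(\Q_v)$. Item (1) and the first paragraph give $\mathcal X(\Q)\neq\emptyset$ and the lower bound. The upper bound follows from Theorem \ref{thm:A}, with a weight $w\geq0$ that equals $1$ on the unit ball.
\end{proof}

\end{document}
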